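# Almost optimal fully dynamic clustering for sums of radii and diameters

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the $k$-sum-of-radii and $k$-sum-of-diameters problems when points of a metric space are inserted and deleted. For $k$-center and $k$-median, constant-factor approximations can be maintained in time nearly linear in $k$. For the two sum objectives, the known dynamic algorithms need $k^{O(1/\epsilon)}\log\Delta$ time per update, where $\Delta$ is the aspect ratio, and their approximation ratios are large constants. We determine the best possible ratio and, up to subpolynomial factors, the best possible update time.

- For both problems we maintain a $(2+\epsilon)$-approximation with at most $k$ clusters in time $k\,n^{o(1)}\log\Delta$ per operation, against an oblivious adversary.
- This gives static $(2+\epsilon)$-approximations in time $n^{1+o(1)}k$. The best published polynomial-time ratios are $3+\epsilon$ for radii and $6+\epsilon$ for diameters.
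- Any bounded ratio is known to require $\Omega(k)$ update time. A ratio below 2 requires $\Omega(n)$ update time for radii, and it is known to be NP-hard for diameters.

## 1 Introduction

Let $P$ be a set of points in a metric space. In the *$k$-sum-of-radii* problem we cover $P$ by at most $k$ balls centered in $P$, and minimize the sum of their radii. In the *$k$-sum-of-diameters* problem we partition $P$ into at most $k$ clusters, and minimize the sum of their diameters. We denote the optimal values by $\mathrm{OPT}_r$ and $\mathrm{OPT}_d$. They satisfy $\mathrm{OPT}_r\le \mathrm{OPT}_d\le 2\,\mathrm{OPT}_r$.

In the *fully dynamic* setting, $P$ is initially empty and each update inserts or deletes one point. The points currently in $P$ are *live*, and $n$ is a given upper bound on their number. The algorithm can look up the distance between any two points inserted so far. All nonzero distances lie in $[1,\Delta]$. A query asks for a solution or for its value. The adversary is *oblivious*: it fixes the metric and the operations in advance.

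Fichtenberger, Henzinger and Wiese [13] gave the first dynamic constant-factor approximations for the two problems (see also [2]). Their ratios are $13.008+\epsilon$ and $26.016+\epsilon$, and their update time is $k^{O(1/\epsilon)}\log\Delta$. They also proved a lower bound of $\Omega(k)$ on the update time. This bound has been matched up to logarithmic factors for $k$-center, with the optimal ratio $2+\epsilon$ [2], and for $k$-median [3]. For the sum objectives, both the ratio and the dependence on $k$ have remained open.

> *What is the best ratio that can be maintained for the sum of radii and the sum of diameters, and can it be maintained in time almost linear in $k$?*

### 1.1 Our results

We answer both parts with one algorithm; see Table 1.

| Setting | Radii | Diameters | Time |
|---|---|---|---|
| Dynamic [13] | $13.008+\epsilon$ | $26.016+\epsilon$ | $k^{O(1/\epsilon)}\log\Delta$ |
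| **Dynamic, Theorem 1** | $\mathbf{2+\epsilon}$ | $\mathbf{2+\epsilon}$ | $k\,n^{o(1)}\log\Delta$ |
| Static [5] | $3+\epsilon$ | $6+\epsilon$ | $n^{O(1/\epsilon)}$ |
| **Static, Corollary 2** | $\mathbf{2+\epsilon}$ | $\mathbf{2+\epsilon}$ | $n^{1+o(1)}k$ |

*Table 1: Approximation ratios and running times. Dynamic times are per operation.*

**Upper bounds.** Our algorithm computes balls, but it competes with the optimal sum of *diameters*.

**Theorem 1.** *For every fixed $\epsilon>0$ there is a randomized fully dynamic algorithm with expected amortized update time and worst-case query time $k\,n^{o(1)}\log\Delta$ against an oblivious adversary. Each query returns at most $k$ balls that are centered at live points and cover $P$. With probability $1-1/\mathrm{poly}(n)$, their total radius is at most $(1+\epsilon)\mathrm{OPT}_d$.*

The total radius is then at most $(2+2\epsilon)\mathrm{OPT}_r$. Assigning each point to the first ball that contains it gives a partition of cost at most $(2+2\epsilon)\mathrm{OPT}_d$. So Theorem 1 yields solutions and value estimates with ratio $2+\epsilon$ for both problems, after rescaling $\epsilon$.

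**Corollary 2.** *For every fixed $\epsilon>0$, both problems have a randomized static $(2+\epsilon)$-approximation with expected running time $n^{1+o(1)}k$.*

**Lower bounds.** Every bounded ratio needs $\Omega(k)$ update time and $\Omega(nk)$ static time [2, 13]. For diameters, every ratio below 2 is NP-hard [9]. For radii, a simple argument rules out ratios below 2 in sublinear update time.

**Theorem 3.** *Let $k\le n/2$. An algorithm that finds a $k$-sum-of-radii solution of cost less than $2\,\mathrm{OPT}_r$ with probability $2/3$ needs $\Omega(n^2)$ distance queries. Hence its dynamic version needs $\Omega(n)$ amortized time per operation, even without deletions.*

The factor $n^{o(1)}$ in Theorem 1 is $2^{(\log n)^{o(1)}}$; we do not obtain a polylogarithmic factor. Its dependence on $\epsilon$ is far too large for practical use.

### 1.2 Technical overview

**Few clusters per scale.** Any point of a cluster can serve as its center if we pay the diameter. Also, the optimal clusters inside a ball of radius $r$ have total diameter at most $2r$, since otherwise we could merge them. We group the distance scales into levels and cut the space hierarchically with balls of random radius. Each region then contains only a few clusters of its own level, and we can afford to guess one point and one radius for each of them.

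**Clusters with many points.** A center must be compared with all points that it is meant to cover, so the centers of populous clusters must change rarely. We draw points uniformly at random, in layers of geometrically decreasing size. Most draws cut out a region of a deeper level. A few become *pivots*, for which we keep all guesses of the radius.

**Clusters with few points.** A wide cluster with few points is rarely drawn, and it can appear within a few updates. Such a cluster gets split among many deeper regions. We treat each of these as one weighted item, and sample items by weight to form additional regions. This never touches the points inside an item.

**Bounded density.** Centers of regions may be deleted long before their layer is rebuilt. We therefore reject draws in crowded places, so that only polylogarithmically many regions of each level lie near any point. This limits how often a cluster is cut. It also ensures that an update changes few regions.

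**At most $k$ balls.** Inside the regions we minimize a Lagrangian cost. The largest clusters need separate treatment, because sampling may miss them: for $k+1$ points, the problem is to find a closest pair. An exchange argument shows that we can find either a point of such a cluster or a substitute ball that saves at least as many balls.

Related work, the origins of the techniques, and the proofs of the lemmas are in the appendix.

## 2 Algorithm for $k$-sum-of-radii and $k$-sum-of-diameters

We prove Theorem 1 with $1+O(\epsilon)$ in place of $1+\epsilon$, for sufficiently small $\epsilon$. We assume $k\le n$. If $|P|\le k$, we return the points of $P$. We write $B(x,r)$ for the closed ball of radius $r$ around $x$.

**Parameters.** Let $L=\lceil C\log n\rceil$ for a sufficiently large constant $C=C(\epsilon)$, and put
$$a=20\ln L,\quad \theta=\frac{\ln a}{12a},\quad h=\Big\lceil\frac1{\epsilon\theta}\Big\rceil,\quad W=2^h,\quad t=W^4,\quad F=L^{3t}.$$
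Then $W=L^{O(1/(\epsilon\ln\ln L))}$. In particular, $a^{10}\le W\le L^{1/100}$ and $F=2^{(\log n)^{o(1)}}$.

A *copy* of the data structure is specified by a power of two $D\in[1,2\Delta]$, a shift $\sigma\in\{0,\dots,h-1\}$ and a bottom level $b\ge0$. It uses
$$\lambda=\frac D{kL},\qquad R_i=\frac{2^{-\sigma}D}{W^{i+2}}\quad(0\le i\le b),\qquad R_{b+1}=0 .$$
We allow only those $b$ with $R_b\ge\lambda$, so $b+2\le L$. The *grid radii* are the numbers $\lambda(1+\epsilon)^i\le5D$ with $i\ge0$. There are at most $L$ of them. A *random ball of level $i$* has radius $(1+u)R_i$, where $u\in[0,1]$ has density proportional to $e^{-au}$.

For each triple $(D,\sigma,b)$ we run $\lceil Le^{W^4}\rceil$ independent copies. A query returns the cheapest solution found by any copy, or one ball of radius $\Delta$ if none is found. We now describe one copy.

### 2.1 Nodes

A copy stores a tree of *nodes*. A node $G$ has a level $j\in\{-1,\dots,b\}$, a set $P(G)\subseteq P$, and a *tray*, which is a list of other nodes. The root has level $-1$, all points of $P$, and an initially empty tray. Every other node has a center, and receives its points and initial tray from its parent. Let $X_{-1}=L^3k$, and $X_j=L^2R_j/R_b$ for $j\ge0$.

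The node keeps a set $U$ of unprocessed points and a collection of *branches*. A branch is a set of at most $t$ balls, and it is *open* or *closed*. It *needs* a point if none of its balls contains that point. Initially $U=P(G)$, and the only branch is empty and open. A *draw* has four steps.

1. Choose $v\in U$ uniformly at random.
2. Each open branch that needs $v$ is charged one draw. With probability $1/X_j$ it takes $v$ as a *pivot*. If it does so and has fewer than $t$ balls, then for each grid radius $r$ we create an open copy of it with the extra ball $B(v,r)$. A branch closes once it has been charged $4LX_j$ draws or has taken $10L$ pivots.
3. The draw is *void* if $j=b$, or if at least $L^4R_{j+1}/R_b$ accepted draws of the current layer (defined below) lie within distance $10R_{j+1}$ of $v$. Otherwise it is *accepted*, and we create a child with center $v$.
   - The child gets level $i$ with probability $R_b/R_i$ for each $j<i<b$, and level $b$ otherwise.
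   - We take a random ball of that level around $v$. The points of $U$ in the ball move to the child.
   - The child *adopts* those nodes of the tray of $G$ that have a larger level than its own and a center in the ball. They move to its tray.
   - The child is appended to the tray of $G$.
4. Points of $U$ that no open branch needs leave $U$ and become *noise* of $G$.

The draws are grouped into *layers* $\ell=\lceil\log n\rceil,\dots,0$. Layer $\ell$ starts with the points left by the earlier layers and draws as long as $|U|\ge2^\ell$. Thus $U$ is empty at the end.

There are at most $F$ branches, and every branch that is open at the end covers all noise of $G$. Since $X_j\le L^3k$, a node makes at most $4L^4Fk$ draws. We put $M=4L^6Fk$.

**Update operation.** Let $\varphi=1/(32LF)$. Each layer counts the updates to $P(G)$ since it was last built. On an update, let $\ell$ be the largest index whose count has reached $\varphi2^\ell$; layer 0 always qualifies.

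We replay the earlier layers for the updated point. It goes to a child, becomes noise, or reaches layer $\ell$. We insert or delete it accordingly, and in the first case we update the child recursively. Then we undo layers $\ell,\dots,0$ and rebuild them on the current points with fresh randomness. A node keeps its center even if that point is deleted.

### 2.2 Cells and covers

A node $x$ of level $i\ge0$ has *weight* $\omega(x)=16R_i$. Suppose $x$ is in the tray of a node $G$ of level $j$. For each level $i'$ with $j<i'<i$, independently, $x$ is a *hub* of level $i'$ with probability $\min\{1,L\omega(x)/R_{i'+1}\}$. In that case it gets a random ball of level $i'$ around its center. These choices are made when $x$ enters the tray.

The hubs group the tray into *cells*. Nodes and cells are both called *objects*. Start with the nodes in the tray as the current objects. For $i'=b-1,\dots,j+1$, go through the hubs of level $i'$ in the order of the tray. Each hub forms a cell of level $i'$ with the hub's center. The *sub-objects* of the cell are the current objects of larger level whose centers lie in the hub's ball, and the cell replaces them. The objects remaining at the end are the sub-objects of $G$.

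The weight of a cell is the total weight of its sub-objects. One tray gives rise to at most $M$ objects. An object *contains* its noise and the points of its sub-objects. By induction, for an object of level $i\ge0$,
$$\text{its points and the centers of all objects below it are within }3R_i\text{ of its center.}\tag{1}$$
Each nonempty object stores one of its live points as a *representative*.

**Plans.** A *plan* for an object $O$ of level $i$ is a set of balls, each centered at a live pivot or at the center of a nonempty sub-object. It *absorbs* the sub-objects whose centers it contains. The *start plans* of a node are its open branches whose balls all have live centers. The only start plan of a cell is the empty set.

For $i\ge0$, we extend each start plan $L^{12t}$ times independently, by $t$ steps each time. A step picks a nonempty unabsorbed sub-object with probability proportional to its weight, and adds a ball around its center with a uniformly random grid radius. We keep the start plans and all intermediate plans.

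A plan is turned into a *cover* of $O$ as follows.

- Move each ball centered at a sub-object to the representative of that sub-object.
- Add $6R_{i+1}$ to every radius.
- Add, recursively, a cover of each nonempty unabsorbed sub-object.

By (1), the resulting balls cover all points of $O$. For $i\ge0$ we also allow the cover consisting of one ball of radius $6R_i$ around the representative of $O$.

The *cost* of a cover is its total radius, and its *count* is its number of balls. The *multipliers* are the numbers $10R_b(1+\epsilon)^{-s}$ for $s=0,1,\dots$, down to the first one that is at most $\lambda$. For each multiplier $\mu$ we compute, bottom-up, a cover of $O$ that minimizes $\text{cost}+\mu\cdot\text{count}$. Call this minimum $\mathrm{val}_\mu(O)$. Then
$$\mathrm{val}_\mu(O)\le\min\{\omega(O),\,16R_i\}.\tag{2}$$
All multipliers optimize over the same family of covers, so the cost of the chosen cover is nondecreasing in $\mu$. We recompute the plans and covers of an object only when it is new or something inside it has changed.

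### 2.3 Combining the covers

The nonempty sub-objects of the root are the *top objects*. Each has an independent uniform label in $[0,1]$.

An *assignment* is a pair $(\mu,z)$, where $\mu$ is a multiplier and $z$ is 0 or a power of $1/(1+\epsilon)$ in $[\epsilon/M,1]$. For the largest multiplier we allow only $z=0$. The assignment gives a top object its cover for $(1+\epsilon)\mu$ if its label is less than $z$, and its cover for $\mu$ otherwise.

Fix an assignment. We identify top objects with their centers, and let $w(S)$ be the total count of a set $S$ of top objects. For every assignment, top object $v$ and grid radius $r$, we maintain $w(B(v,r))$ in a table.

**Query operation.** For each assignment and each start plan of the root, we try $L^{12t}$ independent sequences of $t$ moves. A move first chooses two grid radii $r,r'$ and a power of two $y\ge1$ that is at most twice the total count, all uniformly at random.

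Let $V$ be the set of unabsorbed top objects that would be absorbed if every radius in the plan grew by $r'$. The other unabsorbed top objects are *outer*. Sort them by decreasing $w(B(v,r))$ and lay them along $[0,\infty)$, each as an interval whose length is its count. A *$y$-sample* is the object, if any, at a uniformly random position in $[0,y)$. The move then performs one of five actions, chosen uniformly.

- **(M1)** Add a ball of radius $r$ around an unabsorbed object, chosen proportionally to its cost.
- **(M2)** Increase the radius of a random ball of the plan by $r'$.
- **(M3)** Add a ball of radius $r$ around an object of $V$, chosen proportionally to its count.
- **(M4)** Add a ball of radius $r$ around a $y$-sample.
- **(M5)** Take $L^2$ independent $y$-samples. Add a ball of radius $r'$ around the top object that has the most of them within distance $r'$.

An action that is impossible does nothing. Each plan encountered gives a cover of $P$, using the assigned covers for the unabsorbed objects. The copy returns the cheapest of these covers that has at most $k$ balls. So every returned solution is feasible.

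**Update time.** From now on, *w.h.p.* means with probability $1-e^{-\Omega(L)}$. Appendix B justifies union bounds over the whole data structure.

**Lemma 4.** *At any fixed time, the following holds w.h.p. for each node $G$, each level $i$ larger than that of $G$, and each point $x$ occurring in the data structure. The children of $G$ with level at least $i$ and center in $B(x,5R_i)$ have total weight at most $L^7R_i$. For the nodes in the tray of $G$, the same bound holds with $L^8R_i$. At most $L^{10}$ hubs of level $i$ in this tray are centered in $B(x,5R_i)$.*

**Lemma 5.** *A copy has expected amortized update time and worst-case query time $k\,F^{O(1)}$.*

## 3 Approximation guarantee

Fix a query with $|P|>k$, and let $D$ be the power of two with $D/2<\mathrm{OPT}_d\le D$. We compare the algorithm with a partition in which all cheap merges have been performed.

**Lemma 6.** *There are a number $p\in[\lambda,\epsilon D]$ and a partition $\mathcal K$ of $P$ with total diameter at most $\mathrm{OPT}_d+4\epsilon D$ such that, for every point $x$, live or not:*

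1. *for $r\le\epsilon D$, the ball $B(x,r)$ meets at most $1+r/p$ sets of $\mathcal K$;*
2. *for every $r$, the sets contained in $B(x,r)$ have total diameter at most $2r$;*
3. *$|\mathcal K|\le k$, and if $p\le\epsilon D/2$ then $|\mathcal K|\le k-\epsilon D/(4p)$.*

From now on, *clusters* are the sets of $\mathcal K$. Put $g=a^4$. A shift is *admissible* in two cases.

- In the *dense case*, $R_0\ge gp$. We take the largest $b$ with $R_b\ge gp$.
- In the *separated case*, $R_0\le p/10$. We take $b=0$.

At least half of the shifts are admissible, and in both cases $\lambda\le R_b\le gWp$. We consider a copy with such parameters.

**Bands.** A cluster $K$ has *band* $-1$ if $\operatorname{diam}K>\theta R_0$. Otherwise its band is the largest $j\le b$ with $\operatorname{diam}K\le\theta R_j$. The *price* of a cluster of band $j$ is
$$c_K=(1+\epsilon)\operatorname{diam}K+31R_{j+1}+\lambda .$$

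An object $O$ of level $i$ is *clean* if it meets no cluster of band less than $i$. Its *own* clusters are those of band $i$ that meet it. A sub-object of $O$ is *claimed* if it meets an own cluster of $O$.

A clean object has at most $t$ own clusters. Indeed, Lemma 6 bounds their number by $2W^3/\theta$ for the root, by $8W/\theta$ for $0\le i<b$, and by $1+3gW$ for $i=b$.

The *zone* of a cluster $K$ of band $j$ is the set of points within distance $11R_{j+1}$ of $K$. A ball *serves* $K$ if its center is a live point of the zone and its radius is the smallest grid radius that is at least $\operatorname{diam}K+22R_{j+1}$. Such a ball contains the zone.

**Lemma 7.** *W.h.p., every clean node has a start plan whose balls serve distinct own clusters. Moreover, the unclaimed sub-objects of every clean object of level $i\ge0$ have total weight at most $L^9R_i$.*

We define a budget $(D_O,k_O)$ for each object $O$ other than the root. If $O$ is not clean, the budget is $(\omega(O),0)$. If $O$ is clean, it is
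$$D_O=\sum_{K\text{ own}}c_K+\sum_{Y}D_Y,\qquad k_O=\#\{\text{own clusters}\}+\sum_{Y}k_Y,$$
where $Y$ ranges over the nonempty unclaimed sub-objects of $O$.

**Lemma 8.** *W.h.p., $\mathrm{val}_\mu(O)\le D_O+\mu k_O$ for all these objects and all multipliers.*

**Pieces.** A cluster can appear in several budgets. Let $K$ have band $j\ge0$. An object is *stray* for $K$ if it meets $K$, its level exceeds $j$, and it is a sub-object of an object of level less than $j$.

Let $T_K$ be the number of objects of level $j$ that meet $K$, plus the number of trays that give rise to a stray object for $K$. If this sum is zero, or if $K$ has band $-1$, put $T_K=1$. For $j\ge0$ let
$$\delta_K=(\operatorname{diam}K+6R_{j+1})/R_j\le2\theta .$$

**Lemma 9.** *Let $K$ have band $j\ge0$. W.h.p., the stray objects for $K$ from any one tray have total weight at most $R_{j+1}$. Also, there is a random variable $T'_K\ge1$ with $\mathbb E[T'_K]\le e^{3a\delta_K}$ such that $T_K\le T'_K$ w.h.p.*

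Let $D^*$ and $k^*$ be the sums of the budgets of the unclaimed top objects. Let $t'$ be the number of clusters of band $-1$. An unclaimed sub-object of a clean object is either clean or stray for some cluster. Unfolding the budgets and using Lemma 9, we get
$$D^*+\sum_{K\text{ of band }-1}c_K\le\sum_KT_Kc_K,\qquad k^*+t'\le\sum_KT_K.\tag{3}$$

**Lemma 10.** *There is an admissible shift for which, with probability at least $e^{-W^4}$, the following holds. We have $\sum_KT_Kc_K\le(1+O(\epsilon))\mathrm{OPT}_d$. In the dense case $\sum_KT_K\le k-D/R_b$, and in the separated case $\sum_KT_K\le k$.*

The last two lemmas assume that the conclusions of Lemmas 7–10 hold.

**Lemma 11.** *With probability at least $9/10$ over the labels, some assignment gives the unclaimed top objects total count at most $k-t'$ and total cost at most $D^*+O(\epsilon)D$.*

**Lemma 12.** *Given such an assignment, the query w.h.p. finds a cover with at most $k$ balls and cost at most $D^*+O(\epsilon)D+(1+\epsilon)\sum_{K\text{ of band }-1}c_K$.*

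*Proof of Theorem 1.* Since $W^4=o(L)$, the failure probabilities $e^{-\Omega(L)}$ are negligible compared with $e^{-W^4}$. By (3) and Lemmas 10–12, a copy with the right parameters returns a solution of cost $(1+O(\epsilon))\mathrm{OPT}_d$ with probability at least $e^{-W^4}/2$. So w.h.p. one of the copies does. There are $F^{O(1)}\log\Delta$ copies in total, and Lemma 5 gives the running time. ∎

*Proof of Corollary 2.* Gonzalez's algorithm [14] takes $O(nk)$ time. It finds $k$ balls of a common radius $\rho$ that cover $P$, and $k+1$ points at mutual distance at least $\rho$. Hence $\rho\le\mathrm{OPT}_d\le2k\rho$, and $O(\log(2k))$ values of $D$ suffice. Insert all points and make one query. ∎

## 4 Lower bound for ratios below 2

*Proof of Theorem 3.* Take sets $A$ and $A'$ of $m=\lfloor n/4\rfloor$ points each, and $k-1$ further points at distance 2 from everything. Distances are 1 within $A$ and 2 within $A'$. Choose a uniformly random map $f:A\to A'$ and a uniformly random $x^*\in A$. Distances between $A$ and $A'$ are 1, except that $d(x,f(x))=2$ for $x\ne x^*$. Then $\mathrm{OPT}_r=1$, and every solution of cost less than 2 has $x^*$ as the center of its only ball of radius at least 1.

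Run the algorithm for at most $m^2/100$ distance queries on the variant in which $d(x^*,f(x^*))=2$ as well. This run is independent of $x^*$. At most $m/10$ points of $A$ are compared with more than $m/10$ points of $A'$. For each $x$, the point $f(x)$ is among its first $m/10$ partners with probability at most $1/10$.

So the pair $(x^*,f(x^*))$ is queried with probability at most $1/5$. If it is not queried, the runs on the two instances agree. Hence the algorithm succeeds within this budget with probability at most $1/5+1/m$. ∎

## A Related work

**Static algorithms.** The polynomial-time ratio for the sum of radii was lowered from $3.504+\epsilon$ [7] to $3.389$ [11] and then to $3+\epsilon$ [5]. Gibson et al. [12] gave a quasi-polynomial approximation scheme, which yields ratio $2+\epsilon$ for diameters in quasi-polynomial time. With running time exponential in $k$, ratio $2+\epsilon$ for radii is due to Chen et al. [8], and approximation schemes for both problems are due to Grandoni, Gupta and Yadav [15].

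**Dynamic algorithms.** The reduction in [13] turns a static ratio $\alpha$ for radii into a dynamic ratio $6+2\alpha+\epsilon$. Combined with [5], it gives $12+\epsilon$. Its update time does not depend on $n$, so it is faster than ours for very small $k$. Henzinger, Leniowski and Mathieu [16] study a variant with opening costs in doubling metrics.

**Techniques.** Several ingredients come from earlier work.

- Random partitions and the merging bound behind Lemma 6(2) underlie [12]. Related density bounds appear in [20].
- Picking an uncovered point and guessing its radius is standard in parameterized algorithms such as [8].
- Choosing a level with probability inversely proportional to its radius follows Fotakis and Koutris [10].
- Truncated exponential radii are due to Bartal [1], and shifting to Hochbaum and Maass [17].
- The layers follow Mettu and Plaxton [19] and their dynamic version [4]. Random centers for dynamic clustering appear in [6].
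- Lagrangian relaxation for these objectives goes back to [7].
- The argument for Theorem 3 is of a standard type; compare [18].

## B Running time

**Conventions.** Fix a point in time. The updates that a node receives depend only on the random choices of its ancestors. Given these choices, the times at which its layers were last built are fixed. We can therefore expose the nodes top-down and the draws of each node in order. The hubs, plans and labels can be exposed afterwards.

A point is *dead* if it is no longer in $P$. Fewer than $\varphi2^\ell$ of the initial points of layer $\ell$ are dead, so each draw is dead with probability at most $\varphi$. Once the ball of a child contains a point, that point is absent from $U$ in all later draws, including those of later layers.

The first layer of the root is rebuilt at least once every $n$ updates. So only a fixed set of at most $2n$ points occurs in the data structure. Each layer of a node $G$ accepts at most $2|P(G)|$ draws, so there are at most $2nL^2+1$ nodes. Our union bounds thus range over $n^{O(1)}F^{O(1)}$ events, which is affordable because $C$ is large.

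We use the following Chernoff bounds for sequential trials. If each of at most $m$ trials succeeds with conditional probability at most $q$, then w.h.p. at most $2mq+L$ succeed. If each of $m$ trials succeeds with conditional probability at least $q$, and $mq\ge L$, then w.h.p. at least $mq/2$ succeed.

### B.1 Proof of Lemma 4

Let $G$ have level $j$. We claim that $G$ accepts at most $L^5R_i/R_b$ draws in $B(x,5R_i)$. For $i=j+1$, this follows from the rule for void draws, as there are at most $L$ layers. For $i>j+1$, each such draw has level $i-1$ with probability $R_b/R_{i-1}$, and then its ball contains $B(x,5R_i)$. So w.h.p. there are at most $LR_{i-1}/R_b$ such draws.

For each $i'\ge i$, w.h.p. at most $3L^5R_i/R_{i'}$ of these draws have level $i'$. Summing the weights over $i'$ gives the first bound. Every node in the tray is a child of $G$ or of an ancestor of $G$, which gives the second. The expected number of hubs in question is then at most $L\cdot L^8R_i/R_{i+1}=L^9W$, which gives the third. ∎

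### B.2 Proof of Lemma 5

We may assume the conclusions of Lemma 4. They fail with probability $e^{-\Omega(L)}$, and an update always takes at most $n^{O(1)}F^{O(1)}$ time.

*Draws.* Suppose a node builds layers on $N$ points. It makes at most $M$ draws, each costing $NF^{O(1)}$. At most $N$ draws are accepted, and each of those also scans the tray in time $O(M)$. Every point moves to at most one child. Including all descendants, the time is $NMF^{O(1)}$ and at most $LN$ draws are accepted.

An update visits at most $L$ nodes, and replaying the layers of one node takes time $MF^{O(1)}$. Layer $\ell$ receives at most $2^{\ell+2}$ points, and it triggers a rebuild only after $\varphi2^\ell$ updates. So an update causes amortized time $MF^{O(1)}$ and amortized $F^{O(1)}$ accepted draws.

*Trays.* An accepted draw has level $i$ with probability at most $R_b/R_i$. It then creates a node of weight $16R_i$ and moves nodes of total weight at most $L^8R_i$. Hence the expected weight that enters or leaves trays is $L^{O(1)}R_b$ per accepted draw, including the later undoing. Every weight is at least $R_b$, so the expected number of tray changes is $L^{O(1)}$ per accepted draw.

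For each hub we store the tray nodes in its ball. This costs $O(ML)$ per tray change. By Lemma 4, each tray node is in at most $L^{11}$ of these lists. So the cells of a tray, with their plans and covers, can be recomputed in time $F^{O(1)}$ per tray node. This is needed only for new nodes and for the at most $L$ nodes containing the updated point.

*The table.* Suppose a node $x$ enters or leaves the tray of the root. Apart from $x$, this can affect only two kinds of objects:

- for each level $i$, the cells of level $i$ centered within $5R_i$ of $x$;
- for each level $i$ at which $x$ is a hub, the objects of larger level centered within $2R_i$ of $x$.

There are at most $L^{11}$ objects of the first kind, and at most $L^9R_i/R_b$ of the second kind for level $i$. The hub choices are independent of the draws. So the expected number of affected objects is $L^{O(1)}\omega(x)/R_b$.

In addition, the top object containing the updated point changes. Thus an update changes $F^{O(1)}$ top objects, in the expected amortized sense. Each change costs $ML^{O(1)}$ time in the table.

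*Queries.* There are $L^{O(1)}$ assignments, and a move takes time $ML^{O(1)}$. The chosen cover is listed by following stored pointers to the nonempty unabsorbed sub-objects. Each of them contributes a ball and the depth is at most $L$, so this takes time $O(kL)$. Finally, $M=kF^{O(1)}$. ∎

## C Approximation guarantee

### C.1 Proof of Lemma 6

Start with an optimal partition. Merging all sets that meet $B(x,r)$ increases the total diameter by at most $2r$.

Run a stage for each $q=\lambda,2\lambda,4\lambda,\dots$ with $q\le\epsilon D$. In stage $q$, as long as some ball of radius $r\le\epsilon D$ meets more than $1+r/q$ sets, merge these sets and charge $2r$. This charges at most $2q$ for each set saved. The first stage charges at most $2\lambda k\le\epsilon D$.

Stop as soon as the later stages have charged more than $\epsilon D$ in total. They have then charged at most $3\epsilon D$. If we stop in stage $q$, put $p=q/2$; at least $\epsilon D/(2q)=\epsilon D/(4p)$ sets have been saved. If we never stop, let $p$ be the last value of $q$, so that $p>\epsilon D/2$.

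In both cases stage $p$ was completed. This gives property 1, which later merges preserve. Finally, as long as property 2 fails for some ball, merge the sets contained in it. This lowers the total diameter. ∎

### C.2 Proof of Lemma 7

Let $G$ be a clean node of level $j$. Call a cluster *small* if its band exceeds $j$.

*Accepted draws in small clusters.* For a small cluster $K$ of band $i$, put $m_K=LR_i/R_b$. An accepted draw in $K$ has a ball containing $K$ with probability at least $R_b/R_i$. So w.h.p. $G$ accepts at most $m_K$ draws in $K$.

We have $m_K\le L(1+W\operatorname{diam}K/(\theta R_b))$. For $R_{j+1}\le r\le10R_0$, Lemma 6 and $R_b\le gWp$ give
$$\sum_{K\text{ small},\ K\cap B(x,r)\ne\emptyset}m_K\le L\Big(1+\frac rp+\frac{4Wr}{\theta R_b}\Big)\le\frac{L^2r}{10R_b}.\tag{4}$$
Taking $r=2R_j$ shows that $G$ accepts at most $X_j$ draws in small clusters. For the root, the same bound follows from $\sum_Km_K\le L(k+2WD/(\theta\lambda))\le L^3k$.

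*Void draws.* Let $j<b$, fix a layer, and put $N=L^4R_{j+1}/R_b$. Let $K$ be a small cluster with a point outside the zones of all own clusters of $G$. Then $K$ is farther than $10R_{j+1}$ from every own cluster. Let $J_K$ be the set of dead initial points of the layer within distance $10R_{j+1}$ of $K$. By (4), a draw in $K$ can be void only after more than $N/2$ draws of the layer have hit $J_K$.

Put $\gamma_K=16m_K/N\le1$. As long as $|K\cap U|>\gamma_K|J_K|$, a draw in $K\cup J_K$ falls in $K$ with probability at least $\gamma_K/2$. If this inequality persisted for $N/2$ such draws, then w.h.p. at least $2m_K$ of them would fall in $K$. All of those would be accepted, contradicting the bound $m_K$. As $U$ only shrinks within a layer, we conclude that
$$|K\cap U|\le\gamma_K|J_K|\quad\text{whenever a draw in }K\text{ would be void.}$$
By (4) with $r=10R_{j+1}$, the sum $\sum_K\gamma_K|J_K|$ is at most the number of dead initial points of the layer.

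Call a draw *wasted* if it is dead, or if it is void and outside the zones of the own clusters. We have shown that a draw is wasted with probability at most $2\varphi$. This also holds for $j=b$, where every live point of $G$ is in an own cluster. The node makes at most $4LFX_j$ draws, so w.h.p. at most $X_j$ are wasted.

*The start plan.* Consider a branch whose balls serve distinct own clusters; the empty branch is one. Call a draw charged to it *useful* if it is a live point in the zone of an own cluster. The branch does not yet serve that cluster, since it needs the point. At most $2X_j$ of the draws charged to it are not useful.

W.h.p. the branch takes fewer than $10L$ pivots in its first $4LX_j$ draws. So if it closes, it has been charged at least $LX_j$ useful draws. W.h.p. one of them is a pivot, and then a copy of the branch serves one more own cluster. There are at most $t$ own clusters, so repeating this argument leads to a branch that never closes.

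*Weights.* For a cell, the weight bound follows from (1) and Lemma 4. Now let $G$ have level $j\ge0$. The nodes adopted by $G$ have total weight at most $L^8R_j$, by Lemma 4 applied to its ancestors.

A child of $G$ that meets no own cluster has a center that is dead or in a small cluster. There are at most $2X_j$ such children. W.h.p. at most $4X_jR_b/R_i+L$ of them have level $i$, so their total weight is at most $L^4R_j$. Every unclaimed sub-object consists of tray nodes of these two kinds. ∎

### C.3 Proof of Lemma 8

We use induction from level $b$ to level 0. If $O$ is not clean, apply (2). Let $O$ be clean and of level $i$. Begin with the start plan from Lemma 7, or with the empty plan if $O$ is a cell. By (1), a ball that serves $K$ absorbs every sub-object that meets $K$.

If $i=b$, there are no sub-objects and this plan suffices. Otherwise, suppose the claimed unabsorbed sub-objects have total weight at least $R_{i+1}$. By Lemma 7, the next step picks one of them with probability at least $1/(1+L^9W)$. The chosen sub-object meets an own cluster $K$ that has no ball yet. With probability at least $1/L$, the step picks the smallest grid radius that is at least $\operatorname{diam}K+6R_{i+1}$. The new ball then absorbs every sub-object that meets $K$.

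Each such step succeeds with probability at least $L^{-11}$, and at most $t$ steps are needed. So w.h.p. some stored plan has at most one ball per own cluster and leaves claimed weight less than $R_{i+1}$ unabsorbed.

In the resulting cover, the ball for $K$ has radius at most $c_K$. If any claimed sub-objects remain, some own cluster $K$ has no ball, and by (2) their total value is at most $R_{i+1}\le c_K$. The induction hypothesis applies to the unclaimed sub-objects. ∎

### C.4 Proof of Lemma 9

Let $Z$ be the set of all points, live or dead, within distance $3R_{j+1}$ of $K$. By (1), every object of level greater than $j$ that meets $K$ is centered in $Z$.

*Stray objects.* These exist only if $j<b$. The stray objects from one tray consist of tray nodes of level greater than $j$ centered within $6R_{j+1}$ of $K$. Suppose the tray nodes with these two properties have total weight more than $R_{j+1}$. Then w.h.p. one of them is a hub of level $j$. Its ball contains $Z$, so this tray has no stray object for $K$.

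*One random ball.* A ball *cuts* $Z$ if it meets $Z$ without containing it. For $i\le j$ put $\delta_i=\delta_KW^{i-j}$ and $\kappa_i=e^{a\delta_i}-1$. Then $\operatorname{diam}Z\le\delta_iR_i$.

For the variable $u$ of a random ball, let $H(x)=\Pr[u\ge x]+e^{-a}/(1-e^{-a})$. This equals $e^{-ax}/(1-e^{-a})$ on $[0,1]$ and is constant on either side of this interval. Hence $H(x)\le e^{a\delta}H(x+\delta)$ for all $x$ and all $\delta\ge0$. For a random ball of level $i$ with any fixed center, it follows that
$$\Pr[\text{it cuts }Z]\le\kappa_i\big(\Pr[\text{it contains }Z]+2e^{-a}\big).\tag{5}$$

*Counting pieces.* For a node $G$ of level less than $j$, list the balls of its children of level at most $j$, in order, followed by the balls of its hubs of level $j$. Stop the list at the first ball that contains $Z$. That ball takes all remaining points of $K$ and all remaining objects of level greater than $j$ centered in $Z$.

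Define $T(G)$ by summing over the listed balls that meet $Z$. A ball of level $j$ contributes 1, and a child $G'$ of smaller level contributes $T(G')$. Add 1 if no listed ball contains $Z$.

Every object of level $j$ that meets $K$ is counted by the node that creates it. A node that adopts a deeper object meeting $K$ has a ball that meets $Z$. Thus every tray with a stray object is counted too, and $T_K\le T(\text{root})$.

To define $T'_K$, keep in each list only the first $2L^{10}$ balls of each level $i$ that are centered within $2R_i$ of $Z$. By Lemma 4, w.h.p. this changes nothing.

Put $\eta=4L^{10}e^{-a}$ and $\kappa=\sum_{i=0}^j\kappa_i$. Define $f_j=1$ and $f_{i-1}=f_i(1+\kappa_i)(1+\eta\kappa)$. We show by induction that a node of level $i-1$ has expected truncated count at most $f_{i-1}$, whatever its input.

Let $\pi_{i'}$ be the probability that its list ends with a ball of level $i'$ containing $Z$. By (5), the expected number of cutting balls of level $i'$ is at most $\kappa_{i'}(\pi_{i'}+\eta)$. The expected count is therefore at most
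$$\Big(1-\sum_{i'=i}^j\pi_{i'}\Big)+\sum_{i'=i}^jf_{i'}\big((1+\kappa_{i'})\pi_{i'}+\eta\kappa_{i'}\big)\le f_i(1+\kappa_i)+\eta\kappa f_i\le f_{i-1}.$$

Finally, $\sum_i\delta_i\le2\delta_K$ and $\kappa\le2a^2\delta_K$, while $\eta=4L^{-10}$. So $f_{-1}\le\exp(2a\delta_K+L\eta\kappa)\le e^{3a\delta_K}$. ∎

### C.5 Proof of Lemma 10

*The shift.* Put $f_K=e^{3a\delta_K}$, and $f_K=T'_K=1$ for band $-1$. Since $e^{6a\theta}=\sqrt a$, convexity gives
$$f_K\le1+\sqrt a\,\delta_K/(2\theta).\tag{6}$$

For $\operatorname{diam}K>0$, let $x_K$ be the unique number in $(1/W,1]$ of the form $W^s\operatorname{diam}K/(\theta R_0)$ with $s$ an integer. As $\sigma$ varies, $x_K$ visits each dyadic subinterval of $(1/W,1]$ once. So the averages of $x_K$ and of $1/(Wx_K)$ over all shifts are at most $2/h$.

If $K$ has band $j$, then $R_{j+1}\le\operatorname{diam}K/(\theta Wx_K)$. If $j\ge0$, then also $\delta_K\le\theta x_K+6/W$. Hence
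$$f_Kc_K\le\sqrt a\,\lambda+\operatorname{diam}K\cdot\Big(1+\epsilon+O\Big(\sqrt a\,x_K+\frac1{\theta Wx_K}+\frac{\sqrt a}{\theta^2W}\Big)\Big).$$
Clusters of diameter zero have $f_Kc_K=\lambda$. The last term in the parentheses averages to $O(\epsilon)$ over all shifts, and thus also over the admissible ones. Moreover, $\sqrt a\,\lambda k\le\epsilon D$. So some admissible shift satisfies
$$\sum_Kf_Kc_K\le\sum_K\operatorname{diam}K+O(\epsilon)D.\tag{7}$$

*Dense case.* Apply Markov's inequality to the nonnegative variable $\sum_K(T'_Kc_K-\operatorname{diam}K)$. By (7) and Lemma 6, the cost bound holds for the $T'_K$ with probability $9/10$.

Next, $\delta_K\le7\operatorname{diam}K/(\theta R_b)$, and the total diameter is at most $2D$. So (6) gives $\mathbb E\sum_K(T'_K-1)\le a^3D/R_b$. With probability $9/10$, this sum is at most $10a^3D/R_b$. Since $R_b\ge a^4p$, Lemma 6(3) gives $k-|\mathcal K|\ge\epsilon a^4D/(4R_b)\ge(10a^3+1)D/R_b$. This proves the count bound.

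*Separated case.* Here $b=0$. Only the root creates balls, and each ball can meet at most one cluster, by Lemma 6(1). We show that with probability at least $e^{-W^4}$, no cluster of band 0 is cut before it is contained in a ball. Then every $T_K$ equals 1, and (7) finishes the proof.

Let $q_s$ be the conditional probability that the $s$-th ball makes such a cut, given its center and the past. Consider the modified process in which each radius is conditioned on making no such cut. The probability we want equals $\mathbb E'\prod_s(1-q_s)$, where $\mathbb E'$ refers to the modified process.

Suppose the $s$-th ball can cut $K$, and put $\kappa_K=e^{a\delta_K}-1$. The density of $u$ is decreasing and $\delta_K\le\theta$, so $1-q_s\ge e^{-a\theta}-2e^{-a}\ge1/a$. By (5),
$$-\ln(1-q_s)\le\frac{q_s}{1-q_s}\le\kappa_K(\pi'_s+2ae^{-a}),$$
where $\pi'_s$ is the conditional probability that the ball contains $K$ in the modified process.

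For each $K$, the values $\pi'_s$ have expected sum at most 1. By the rule for void draws, at most $L^5$ balls can reach $K$. Jensen's inequality now bounds the probability from below by $\exp(-2\sum_K\kappa_K)$. Finally, $2\sum_K\kappa_K\le2a^2\cdot2D/R_0\le4a^2W^3\le W^4$. ∎

### C.6 Proof of Lemma 11

All totals in this proof are over the unclaimed top objects. By (3) and Lemma 10, $k^*\le k-t'$ and $D^*\le2D$. Let $C(\mu)$ be the total cost for the assignment $(\mu,0)$, and put $\tau=(1+\epsilon)D^*+2\epsilon D$.

For the smallest multiplier, Lemma 8 gives $C(\mu)\le D^*+\lambda k\le\tau$.

For the largest multiplier $\mu=10R_b$, the total count is at most $k-t'$. In the dense case, Lemma 8 bounds it by $k^*+D^*/\mu\le k^*+D/R_b\le k-t'$. In the separated case, each of these objects is clean and has an own cluster. Its value is less than $2\mu$ by (2), so it uses one ball, and the total count is at most $k^*$.

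So we are done if the largest multiplier has cost at most $\tau$. Otherwise there are consecutive multipliers $\mu$ and $\mu'=(1+\epsilon)\mu$ with $C(\mu)\le\tau<C(\mu')$.

Consider any assignment $(\mu,z)$. Divide the inequality of Lemma 8 for each object by the multiplier that the object uses, and sum. This gives
$$\text{count}\le k^*+\frac{(1+\epsilon)D^*-\text{cost}}{\mu'}.$$
It therefore suffices to find $z$ with cost between $(1+\epsilon)D^*$ and $\tau+O(\epsilon)D$.

Put $y=\tau-C(\mu)$ and $\Gamma=C(\mu')-C(\mu)\le MD$. If $y\le\epsilon D$, take $z=0$. Otherwise there is an allowed $z$ with $y\le z\Gamma\le(1+\epsilon)y$. The cost for $(\mu,z)$ is then $C(\mu)$ plus a sum of independent terms in $[0,16R_0]$, with total mean $z\Gamma$. Its variance is at most $16R_0z\Gamma=O(D^2/W^2)$. By Chebyshev's inequality, it is within $\epsilon D$ of its mean with probability $9/10$. ∎

### C.7 Proof of Lemma 12

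Begin with the start plan of the root from Lemma 7. The own clusters that it does not serve are *pending*. For a pending cluster $K$, let $S_K$ be the set of currently unabsorbed top objects that meet $K$. Let $d_K$ be the smallest grid radius that is at least $\operatorname{diam}K+6R_0$. By (1), any two objects of $S_K$ are within distance $d_K$.

We show that each move, with probability at least $L^{-6}$, does one of two things:

- it adds a ball of radius $d_K$ and *retires* the pending cluster $K$; or
- it finishes, using at most one more ball and extra radius at most $(1+\epsilon)\sum_{K\text{ pending}}d_K$.

Thus at most $t$ moves are needed, and w.h.p. one of the tried sequences succeeds. The final plan has at most $t'$ balls. After conversion to a cover, these balls have total radius at most $(1+\epsilon)\sum_{K\text{ of band }-1}c_K$. It remains to control the cost and the count of the unabsorbed objects.

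*First phase: cost.* Suppose the union of the sets $S_K$ has cost more than $\epsilon D$. The other unabsorbed objects are unclaimed and have total cost at most $3D$. So (M1) picks an object in some $S_K$ with probability at least $\epsilon/4$. With $r=d_K$, the new ball absorbs $S_K$, and we retire $K$.

When this phase ends, the unabsorbed objects have total cost at most $D^*+O(\epsilon)D$. Later moves cannot increase it.

*Second phase: count.* Let $s$ be the total count of the unabsorbed objects minus $k-t'$. We are finished once $s\le0$. We maintain the invariant
$$s\le w\Big(\bigcup_{K\text{ pending}}S_K\Big),$$
which holds initially by the choice of the assignment.

Suppose $s>0$, and let $K$ be a pending cluster with $w(S_K)\ge s/t$. Assume the move chooses $r=d_K$, and chooses $r'$ to be the smallest grid radius that is at least the sum of all pending $d_{K'}$. A ball of radius $r$ around an object of $S_K$ absorbs $S_K$ and lets us retire $K$.

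*Case 1: enlarging some ball of the plan by $r'$ absorbs count at least $s$.* Then (M2) finishes. In the remaining cases we have $w(V)\le ts$.

*Case 2: $w(S_K\cap V)\ge s/(2t)$.* Then (M3) picks an object of $S_K$ with probability at least $1/(2t^2)$.

In the remaining cases, the outer objects of $S_K$ have count at least $s/(2t)$. Let $H$ be the set of outer objects $v$ with $w(B(v,r))\ge w(S_K)$. It is a prefix of the sorted order, and it contains the outer objects of $S_K$. Assume the move chooses $y$ with $w(H)\le y<2w(H)$.

Call $v\in H$ *good* if $v\in S_K$, or if $B(v,r)$ avoids $S_{K'}$ for every other pending cluster $K'$. Since $v$ is outer, $B(v,r)$ contains no absorbed object. So for good $v\notin S_K$, adding this ball lowers $s$ by at least $w(S_K)$ and leaves the other sets $S_{K'}$ unchanged. Hence every good $v$ lets us retire $K$ and keep the invariant.

*Case 3: the good objects have count at least $w(H)/(32t^2)$.* Then (M4) picks a good object with probability at least $1/(64t^2)$.

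*Case 4: none of the above.* The good objects have count at least $s/(2t)$, so $w(H)>16ts$. More than half of the count of $H$ is not good. So for some pending $K'\ne K$, the objects $v\in H$ for which $B(v,r)$ meets $S_{K'}$ have count at least $w(H)/(2t)\ge y/(4t)$.

All of these objects are within distance $d_K+d_{K'}\le r'$ of any fixed object of $S_{K'}$. By Chernoff bounds, (M5) w.h.p. selects a ball that contains a $y$-sample with probability at least $1/(8t)$. This ball absorbs count at least $y/(8t)>s$, so the move finishes.

In every case, the required action and parameters are chosen with probability $\Omega(L^{-3}/t)$. Since $t\le L^{1/25}$, each move succeeds with probability at least $L^{-6}$. ∎
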